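\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\vt}{\mathbin{\bar\otimes}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\rank}{rank}

\title[Lattices in Products and the LLP]{Failure of the Local Lifting Property for Lattices in Products of Locally Compact Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

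\begin{abstract}
A discrete group has the local lifting property (LLP) if unital completely positive maps from its full $C^*$-algebra to a quotient algebra can be lifted on every finite dimensional operator system. We show that a lattice in a product of two locally compact groups never has the LLP, provided that each factor contains a discrete non-abelian free group. This applies to $\SL_2(\Z[1/p])$, to Hilbert modular groups, and to the simple groups of Burger and Mozes. The main step is a random construction of finite models for commuting translations of $(G_1\times G_2)/\Gamma$. Together with a shorter argument for simple groups, this shows that no lattice in a semisimple group of rank at least two has the LLP, which answers a question of Fournier-Facio and Willett.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A unital $C^*$-algebra $A$ has the {\em lifting property} (LP) if every unital completely positive (ucp) map $\varphi:A\to B/J$ into a quotient $C^*$-algebra has a ucp lift $A\to B$. It has the {\em local lifting property} (LLP) if the restriction of every such $\varphi$ to every finite dimensional operator system has a ucp lift. We say that a countable group $\Gamma$ has one of these properties if its full $C^*$-algebra $C^*(\Gamma)$ does. By a theorem of Kirchberg \cite{kirchberg}, $\Gamma$ has the LLP exactly when there is only one $C^*$-norm on $C^*(\Gamma)\otimes B(\ell^2)$.

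Amenable groups \cite{ce} and free groups \cite{kirchberg} have the LP; see \cite{ozawa} for a survey. In \cite{thom} Thom constructs groups without the LLP. In \cite{isw} Ioana, Spaas, and Wiersma use 2-cocycles that tend to the trivial one to show that $\Z^2\rtimes\SL_2(\Z)$ does not have the LLP. Since the LLP passes to subgroups, neither does $\SL_n(\Z)$ for $n\ge3$. Their method rests on relative property (T), and needs suitable cocycles on the group or on one of its subgroups. In the introduction of \cite{fw} Fournier-Facio and Willett raise the question of whether higher rank arithmetic groups always fail the (L)LP.

For this question the lattices in products of rank one groups present a particular difficulty. Groups such as $\SL_2(\Z[1/p])$ and $\SL_2(\Z[\sqrt2])$ have the Haagerup property, so they have no infinite subgroup with relative property~(T). They also contain no product of two non-abelian free groups. Our main result covers these lattices, and uses no arithmetic. Throughout the paper locally compact groups are assumed to be second countable.

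\begin{thm}\label{main}
Let $G_1$ and $G_2$ be locally compact groups, each containing a discrete non-abelian free subgroup. Then no lattice in $G_1\times G_2$ has the LLP.
\end{thm}

The lattice need not be cocompact, linear, or residually finite. After treating simple groups separately we get a complete answer to the question.

\begin{thm}\label{higher}
Let $G=\prod_{i=1}^r\mathbf G_i(k_i)$, where each $k_i$ is a local field and $\mathbf G_i$ is a connected almost $k_i$-simple algebraic group. If $\sum_i\rank_{k_i}\mathbf G_i\ge2$, then no lattice in $G$ has the LLP. In particular no such lattice has the LP.
\end{thm}

The proof of Theorem~\ref{main} has three parts. First, we extend the obstruction of \cite{isw} so that the cocycles may live on a closed subgroup $H$ of the ambient group, which need not meet the lattice. The price is that certain twisted crossed products must be Connes embeddable. Second, we find suitable cocycles on a subgroup of $\F_3\times\F_3$. A random walk estimate replaces the use of relative property (T), which enters \cite{isw} through the work of Nicoara, Popa, and Sasyk \cite{nps}. Third, we prove the required embeddability by building finite models for the action of $\F_3\times\F_3$ on $(G_1\times G_2)/\Gamma$.

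The third part is the main one. For a single free group, finite models exist for every probability measure preserving action by work of Elek and Lippner \cite{el} and P\u aunescu \cite{paunescu}; see also Bowen \cite{bowen} for homogeneous spaces. We need a model for one free group that is almost invariant under a second one.

The paper is organized as follows. Section~2 collects background on embeddable von Neumann algebras and twisted crossed products. In Section~3 we establish the obstruction (Theorem~\ref{obstruction}), construct the cocycles (Proposition~\ref{rigid}) and the finite models (Theorem~\ref{models}), and prove Theorem~\ref{main}. In Section~4 we treat simple groups and prove Theorem~\ref{higher}. Section~5 gives examples.

\section{Background Information}

\subsection{Embeddable Algebras}

Let $\cR$ be the hyperfinite II$_1$ factor, let $\omega$ be a free ultrafilter on $\mathbb N$, and put $\cR^\omega_\infty=\cR^\omega\vt B(\ell^2)$. All traces are faithful, normal, and semifinite, and all embeddings are normal and trace preserving.

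\begin{defn}
A von Neumann algebra with a trace is {\em embeddable} if it embeds, not necessarily unitally, in $\cR^\omega_\infty$.
\end{defn}

This property passes to corners and tensor products. A nonzero corner of $\cR^\omega_\infty$ of finite trace is isomorphic to $\cR^\omega$. Hence an embeddable algebra of finite trace embeds unitally in $\cR^\omega$ once its trace is normalized. The von Neumann algebra $L(\Lambda)$ of a residually finite group $\Lambda$ is embeddable.

We use the LLP only through the next lemma, which is known; compare \cite{ozawa,isw}. Recall that ucp maps on $C^*(\Gamma)$ are the same thing as unital positive definite functions on $\Gamma$.

\begin{lemma}\label{lift}
Suppose that $\Gamma$ has the LLP and that $M_n$ are embeddable algebras with tracial states. Let $\varphi_n:\Gamma\to M_n$ be uniformly bounded maps that together define a unital positive definite function $\Gamma\to\prod_\omega M_n$. For every finite $S\subset\Gamma$ there are unital positive definite functions $\Phi_n:\Gamma\to M_n$ with $\lim_\omega\|\Phi_n(\gamma)-\varphi_n(\gamma)\|_2=0$ for all $\gamma\in S$.
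\end{lemma}
\begin{proof}
View $M_n$ inside $\cR^\omega$. The injective algebra $W=\prod_n\ell^\infty(\cR)$ surjects onto $\prod_n\cR^\omega$, and so onto $\prod_\omega\cR^\omega$. Use the LLP to lift the given map to $W$ on the operator system generated by $S$. Use injectivity to extend the lift to $C^*(\Gamma)$. Let $\Phi_n$ be its $n$th coordinate in $\cR^\omega$, followed by the trace preserving expectation onto $M_n$.
\end{proof}

\subsection{Cocycles and Twisted Crossed Products}\label{twisted}

A {\em cocycle} on a locally compact group $H$ is a continuous function $c:H\times H\to S^1$ with $c(g,e)=c(e,g)=1$ and
\begin{equation}\label{cocycle}
c(g,h)c(gh,k)=c(g,hk)c(h,k).
\end{equation}
A {\em $c$-representation} is a weakly measurable map $U$ from $H$ to the unitary group of a separable Hilbert space with $U_gU_h=c(g,h)U_{gh}$.

Let $\Gamma$ be a lattice in a locally compact group $G$, and let $H\le G$ be closed and unimodular. Since $G$ is unimodular, $\Omega=G/H$ has an invariant $\sigma$-finite measure $\nu$. A Borel section identifies $G$ with $\Omega\times H$, and Haar measure with the product measure. In these coordinates
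$$\gamma(y,h)k=(\gamma y,\beta(\gamma,y)hk)\qquad(\gamma\in\Gamma,\ k\in H),$$
where $\beta:\Gamma\times\Omega\to H$ satisfies $\beta(\gamma\delta,y)=\beta(\gamma,\delta y)\beta(\delta,y)$. For a cocycle $c$ on $H$ put
$$c_{\gamma,\delta}(y)=c(\beta(\gamma,\delta y),\beta(\delta,y)).$$
We write $N_c$ for the corresponding twisted crossed product of $L^\infty(\Omega)$ by $\Gamma$. It is generated by $L^\infty(\Omega)$ and unitaries $u_\gamma$ with
$$u_\gamma fu_\gamma^*=f\circ\gamma^{-1},\qquad u_\gamma u_\delta=u_{\gamma\delta}c_{\gamma,\delta}.$$
For integrable $f$, the trace $\Tr(u_\gamma f)$ is $\int f\,d\nu$ if $\gamma=e$ and is zero otherwise.

\section{Main Results}

In Subsection 3.1 we show how cocycles on $H$ obstruct the LLP for $\Gamma$. In Subsection 3.2 we construct such cocycles. In Subsections 3.3 and 3.4 we construct the finite models, and in Subsection 3.5 we prove Theorem~\ref{main}.

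\subsection{An Obstruction From a Subgroup of the Ambient Group}

\begin{defn}
A sequence of cocycles $c_n$ on $H$ is {\em rigid} if $c_n\to1$ pointwise and there are a finite set $K\subset H$ and $\kappa>0$ such that
$$\max_{k\in K}\|U_k\zeta-\zeta\|\ge\kappa\|\zeta\|$$
for every $n$, every $c_n$-representation $U$, and every vector $\zeta$.
\end{defn}

Passing to the conjugate Hilbert space shows that the same inequality then holds for $\bar c_n$-representations. The bimodule construction in the next proof is adapted from \cite{isw}.

\begin{thm}\label{obstruction}
Let $\Gamma$, $G$, and $H$ be as in Subsection~\ref{twisted}, and let $(c_n)$ be a rigid sequence of cocycles on $H$. Suppose that $1_BN_{c_n}1_B$ is embeddable for every $n$ and every $B\subset\Omega$ of finite measure. Then $\Gamma$ does not have the LLP.
\end{thm}

\begin{proof}
Let $D\subset G$ be a fundamental domain for the left action of $\Gamma$, and normalize Haar measure so that $D$ has measure $1$. Fix $\varepsilon>0$ with $4\varepsilon<\kappa^2(1-\varepsilon)$. For $z=(y,h)\in D$ and $k\in K$ there is a unique $\gamma=\gamma(z,k)$ with $\gamma zk\in D$. Choose a finite set $S\subset\Gamma$ and a set $B\subset\Omega$ of finite measure so that each of the sets
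$$D_k=\{z=(y,h)\in D:\ \gamma(z,k)\in S,\ y\in B,\ \gamma(z,k)y\in B\}\qquad(k\in K)$$
has measure at least $1-\varepsilon$.

Put $p=1_B$ and $M_n=pN_{c_n}p$, and define $\varphi_n(\gamma)=pu_\gamma p\in M_n$. The matrices $(pu_\gamma^*u_\delta p)_{\gamma,\delta}$ are positive, and
$$pu_\gamma^*u_\delta p=\varphi_n(\gamma^{-1}\delta)\,\overline{(c_n)_{\gamma,\gamma^{-1}\delta}}.$$
The last factor tends to $1$ in $L^2(B)$ by dominated convergence. Thus $(\varphi_n)$ defines a unital positive definite function with values in $\prod_\omega M_n$. Suppose that $\Gamma$ has the LLP, and take $\Phi_n$ from Lemma~\ref{lift}. After passing to a subsequence we have $\|\Phi_n(\gamma)-\varphi_n(\gamma)\|_2\to0$ for $\gamma\in S$.

We now fix $n$ and drop it from the notation. Let $E$ be the separated completion of $\C[\Gamma]\otimes pL^2(N_c)$ for the form
$$\langle\gamma\otimes x,\delta\otimes x'\rangle=\langle\Phi(\delta^{-1}\gamma)x,x'\rangle.$$
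Left translation gives a unitary representation $\pi$ of $\Gamma$ on $E$, which commutes with the normal right action of $N_c$. Decompose $E=\int_\Omega^\oplus E_y\,d\nu(y)$ over the right action of $L^\infty(\Omega)$. The unitaries $T_\gamma\zeta=\pi(\gamma)\zeta u_\gamma^*$ satisfy $T_\gamma(\zeta f)=(T_\gamma\zeta)(f\circ\gamma^{-1})$. They are therefore given by unitaries $T(\gamma,y):E_y\to E_{\gamma y}$, and almost everywhere
\begin{equation}\label{Tmult}
T(\gamma,\delta y)T(\delta,y)=\overline{c_{\gamma,\delta}(y)}\,T(\gamma\delta,y).
\end{equation}
Let $\xi=e\otimes p$. Since $\|\xi f\|^2=\int_B|f|^2d\nu$, we have $\|\xi(y)\|=1_B(y)$. Put $q=1_{B\cap\gamma^{-1}B}$ and $q'=1_{\gamma B\cap B}$. Then $\varphi(\gamma)=u_\gamma q$, and
$$\langle T_\gamma(\xi q),\xi q'\rangle=\Tr(\Phi(\gamma)\varphi(\gamma)^*),\qquad \|\xi q\|^2=\|\xi q'\|^2=\Tr(\varphi(\gamma)\varphi(\gamma)^*).$$
It follows that
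\begin{equation}\label{close}
\int_{B\cap\gamma^{-1}B}\|T(\gamma,y)\xi(y)-\xi(\gamma y)\|^2d\nu(y)\le2\nu(B)\|\Phi(\gamma)-\varphi(\gamma)\|_2,
\end{equation}
where the norm on the right comes from the normalized trace.

Next we pass from $\Gamma$ to $H$. For $z=(y,h)$ put
$$\tilde T(\gamma,z)=c(\beta(\gamma,y),h)\,T(\gamma,y).$$
By \eqref{cocycle} and \eqref{Tmult} we have $\tilde T(\gamma,\delta z)\tilde T(\delta,z)=\tilde T(\gamma\delta,z)$. Consider the Hilbert space of measurable sections $\zeta(y,h)\in E_y$ with
$$\zeta(\gamma z)=\tilde T(\gamma,z)\zeta(z),\qquad\|\zeta\|^2=\int_D\|\zeta(z)\|^2dz<\infty,$$
and define
$$(U_k\zeta)(y,h)=\overline{c(h,k)}\,\zeta(y,hk).$$
By \eqref{cocycle}, $U_k$ preserves the equivariance condition and $U_kU_l=\overline{c(k,l)}U_{kl}$. It is unitary because $Dk$ is also a fundamental domain. Its matrix coefficients are measurable in $k$ by Fubini's theorem. So $U$ is a $\bar c$-representation.

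Let $\zeta$ be the section with $\zeta(y,h)=\xi(y)$ on $D$. Then $\|\zeta(z)\|\le1$ almost everywhere on $G$, and $\|\zeta\|^2\ge1-\varepsilon$. If $z=(y,h)\in D_k$ and $\gamma=\gamma(z,k)$, then $\zeta(zk)=\tilde T(\gamma,zk)^{-1}\xi(\gamma y)$. Hence
$$\|(U_k\zeta-\zeta)(z)\|\le|c(h,k)c(\beta(\gamma,y),hk)-1|+\|T(\gamma,y)\xi(y)-\xi(\gamma y)\|.$$
Now let $n\to\infty$. The first term tends to $0$ pointwise. The second tends to $0$ in measure on $D_k$, by \eqref{close} and the absolute continuity with respect to $\nu$ of the image in $\Omega$ of the measure on $D$. Outside $D_k$ the left side is at most $2$. Thus
$$\limsup_n\|U_k\zeta-\zeta\|^2\le4\varepsilon<\kappa^2(1-\varepsilon)$$
for all $k\in K$, which contradicts rigidity.
\end{proof}

\subsection{A Rigid Sequence of Cocycles}

Write $\F_3=\langle x,s_1,s_2\rangle=J\rtimes F$, where $F=\langle s_1,s_2\rangle$ and $J$ is freely generated by the elements $gxg^{-1}$ with $g\in F$. Let
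$$H=(J\times J)\rtimes F\le\F_3\times\F_3,$$
with $F$ embedded diagonally. The cocycles below are modeled on Hall's central extensions of wreath products \cite{hall}. As in \cite{isw} and \cite{glebe}, we get finite dimensional projective representations by making the cocycles factor through finite quotients.

\begin{prop}\label{rigid}
There is a rigid sequence of cocycles $c_n$ on $H$ such that $H$ has a nonzero finite dimensional $c_n$-representation for every $n$.
\end{prop}

\begin{proof}
Let $Q_n$ be a finite quotient of $F$ whose kernel contains no nontrivial word of length at most $2n$. Give $Q_n$ its left invariant word metric. For $j\in J$ let $[j]\in(\Z/2)^{Q_n}$ be the image of $j$ under the homomorphism that sends $gxg^{-1}$ to the point mass at the image of $g$. The bilinear form
$$b_n(\alpha,\alpha')=\sum_{\operatorname{dist}(g,h)=n}\alpha(g)\alpha'(h)$$
on $(\Z/2)^{Q_n}$ is translation invariant. Therefore
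$$c_n\big((j_1,j_2)f,\,(j_1',j_2')f'\big)=(-1)^{b_n([j_2],\,f\cdot[j_1'])}$$
is a cocycle on $H$. For fixed arguments it equals $1$ when $n$ is large. It factors through the finite group $(\Z/2)^2\wr Q_n$, whose twisted regular representation is a finite dimensional $c_n$-representation of $H$.

Let $U$ be any $c_n$-representation. Its restriction to $F$ is a representation. For $g\in F$ put $X_g=U_gU_{(x,e)}U_g^*$ and $Y_g=U_gU_{(e,x)}U_g^*$. Then $X_g$ and $Y_h$ anticommute if the images of $g$ and $h$ in $Q_n$ are at distance $n$, and otherwise they commute. Define
$$C_g=\frac{1+X_g}2\cdot\frac{1+Y_g}2,\qquad T=\frac14\sum_{s\in\{s_1^{\pm1},s_2^{\pm1}\}}C_e^*U_sC_e.$$
We claim that the self-adjoint operator $T$ has norm at most $5/(4\sqrt2)$.

If $e=g_0,g_1,\ldots,g_L$ is the simple random walk on $F$, then
$$T^L=\mathbb E[\Pi\,U_{g_L}],\qquad \Pi=C_{g_0}^*(C_{g_1}C_{g_1}^*)\cdots(C_{g_{L-1}}C_{g_{L-1}}^*)C_{g_L}.$$
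Fix the path. The operator $\Pi$ is a product of ``$X$-factors'' $(1+X_g^{\pm1})/2$ and ``$Y$-factors'' $(1+Y_g^{\pm1})/2$. Let $M$ be the matrix over $\Z/2$ with a row for each $X$-factor and a column for each $Y$-factor. Its entry is $1$ exactly when the $Y$-factor stands to the left of the $X$-factor and the two unitaries anticommute. Expanding the product and moving each $X$ to the left gives
$$\Pi=\mathbb E_{\sigma,\tau}\,(-1)^{\sigma^TM\tau}X_\sigma Y_\tau.$$
Here $\sigma$ and $\tau$ are independent uniform $0$-$1$ vectors, and $X_\sigma$ and $Y_\tau$ are the ordered products of the unitaries that they select. For unit vectors $\zeta,\zeta'$ the Cauchy--Schwarz inequality gives, as in Lindsey's lemma,
$$|\langle\Pi\zeta,\zeta'\rangle|^2\le\mathbb E_\sigma\big\|\mathbb E_\tau(-1)^{\sigma^TM\tau}Y_\tau\zeta\big\|^2\le\mathbb P(M\tau=M\tau')=2^{-\rank M},$$
where $\tau'$ is an independent copy of $\tau$.

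Let $h_0,\ldots,h_r$ be the geodesic from $e$ to $g_L$. The walk visits all of these points, and the first visits occur in this order. Select one $X$-factor and one $Y$-factor from each first visit. The entry of $M$ for the $X$-factor at $h_j$ and the $Y$-factor at $h_i$ is $0$ if $j-i<n$, and is $1$ if $j-i=n$. These entries form a triangular pattern, so $\rank M\ge|g_L|-n$. Each step of the walk increases the length with probability at least $3/4$, and so
$$\|T\|^L=\|T^L\|\le2^{n/2}\,\mathbb E\,2^{-|g_L|/2}\le2^{n/2}\Big(\frac34\cdot\frac1{\sqrt2}+\frac14\sqrt2\Big)^L.$$
Letting $L\to\infty$ proves the claim.

Let $K=\{(x,e),(e,x),s_1,s_2\}$. If each element of $K$ moved a unit vector $\zeta$ by less than $1/30$, then $\|T\zeta-\zeta\|<1/10$. This is impossible because $5/(4\sqrt2)<9/10$.
\end{proof}

\subsection{Approximate Orbits Indexed by a Tree}

In this subsection and the next we prove the following.

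\begin{thm}\label{models}
Let $\Gamma$ be a lattice in $G=G_1\times G_2$, and let $\mu$ be the invariant probability measure on $Z=G/\Gamma$. Let $a_1,\ldots,a_d\in G_1$ and $b_1,\ldots,b_d\in G_2$. For every finite $\mathcal F\subset C_c(Z)$ and every $\varepsilon>0$ there are a finite set $M$, a map $\psi:M\to Z$, and permutations $A_i,B_j$ of $M$ with the following properties.
\begin{enumerate}
\item For $f\in\mathcal F$ the average of $f\circ\psi$ is within $\varepsilon$ of $\int f\,d\mu$.
\item All but $\varepsilon|M|$ points $m$ satisfy, for all $i,j$ and all $f\in\mathcal F$,
\begin{gather*}
A_iB_jm=B_jA_im,\\
|f(\psi(A_im))-f(a_i\psi(m))|\le\varepsilon,\qquad|f(\psi(B_jm))-f(b_j\psi(m))|\le\varepsilon.
\end{gather*}
\end{enumerate}
\end{thm}

Here is the idea. The $A_i$ will come from a random graph. Each vertex is labeled by an approximate orbit of the $b_j$, indexed by a large ball in a tree. Each edge is required to respect the labels only on its own percolation cluster in that ball. Applying $b_j$ moves the center of the ball, which affects few of the clusters. It also adds and removes many points on the boundary of the ball. However, the edges that see any one boundary point form a subcritical graph, and for this reason the boundary points can be forgotten one at a time.

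We first fix some parameters. Choose $0<\eta<1$ with $102d^2\eta<\varepsilon$, and then an integer $R\ge1$ with $2d(1-\eta)^R\le1/2$. Let $\mathcal T$ be the Cayley tree of the free group on $t_1,\ldots,t_d$, with edges from $x$ to $t_jx$. Right translations are automorphisms of $\mathcal T$. Let $b$ be twice the number of vertices in a ball of radius $R$, and put $\delta=\eta/b$. From now on a {\em subtree} is a nonempty subtree of $\mathcal T$ with at most $b$ vertices.

Choose compact identity neighborhoods $U_1\subset G_1$ and $W\subset G_2$ such that
\begin{equation}\label{unif}
|f(gz)-f(z)|\le\varepsilon/4\qquad(f\in\mathcal F,\ g\in U_1\times W,\ z\in Z).
\end{equation}
Compact neighborhoods carry their normalized Haar measures. Note that $G_2$ is unimodular, because $G$ has a lattice.

\begin{defn}
A {\em label} on a subtree $T$ consists of a point $z_x\in Z$ for each vertex $x$ and an element $w_e\in W$ for each edge $e$, such that
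$$z_{t_jx}=w_eb_jz_x\qquad\text{when }e=(x,t_jx).$$
We write $L_T$ for the space of labels on $T$.
\end{defn}

A label is determined by one $z_x$ and all the $w_e$. We give $L_T\cong Z\times W^{E(T)}$ the product probability measure $\lambda_T$. It does not depend on the choice of $x$, since $\mu$ is invariant. If $T'$ is obtained from $T$ by adding a leaf along an edge $e$, then $L_{T'}=L_T\times W$ as a measure space.

Let $U_2\subset W$ be another compact identity neighborhood. Given $i$, an element $u\in U_1$, and elements $u_x\in U_2$ for $x\in T$, transform a label $\ell=(z_x,w_e)$ into $\ell'=(z'_x,w'_e)$ by
\begin{equation}\label{move}
z'_x=(u,u_x)a_iz_x,\qquad w'_e=u_{t_jx}\,w_e\,b_ju_x^{-1}b_j^{-1}\quad\text{for }e=(x,t_jx).
\end{equation}
Since $G_1$ commutes with $G_2$, we have $z'_{t_jx}=w'_eb_jz'_x$. So $\ell'$ is a label whenever all the $w'_e$ lie in $W$. Choose $\ell$, $u$, and the $u_x$ independently at random, and let $\kappa_{i,T}$ be the law of $(\ell,\ell')$ restricted to this event. Translation is continuous in $L^1(G_2)$, so we can fix $U_2$ so small that every $\kappa_{i,T}$ has mass at least $1-\delta$.

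\begin{lemma}\label{kernel}
The measure $\kappa_{i,T}$ has a density $K_{i,T}$ with respect to $\lambda_T\times\lambda_T$, and the following hold almost everywhere.
\begin{enumerate}
\item The integral of $K_{i,T}(\ell,\ell')$ in either variable is at most $1$.
\item Let $T'$ be obtained from $T$ by adding a leaf along $e$. The integral of $K_{i,T'}(\ell,\ell')$ over either $w_e$ or $w'_e$ is at most $K_{i,T}(\ell|_T,\ell'|_T)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Fix $\ell$ and a vertex $o\in T$. The law of $z'_o$ is absolutely continuous, since $(u,u_o)$ is uniform in an identity neighborhood of $G$. Reveal the other $u_x$ moving away from $o$. Each one determines a new $w'_e$, whose conditional law is absolutely continuous. So the density exists.

For fixed $u$ and $u_x$, formula \eqref{move} defines a measure preserving bijection of $Z\times G_2^{E(T)}$. Hence $\kappa_{i,T}$ can equally be described by choosing $\ell'$ with law $\lambda_T$, applying the inverse map, and restricting to the event that the result is a label. The two descriptions give (1).

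In the first description, the construction for $T'$ is the construction for $T$ together with independent variables for the new edge and the new leaf, and one more restriction. Dropping that restriction bounds the integral over $w'_e$. The second description bounds the integral over $w_e$ in the same way.
\end{proof}

We now pass to finitely many labels. Finite Borel partitions of $Z$ and $W$, applied to all the $z_x$ and $w_e$, divide each $L_T$ into {\em cells}. We ignore cells of measure zero. Cells can be restricted to smaller subtrees and translated in $\mathcal T$. Let $k_{i,T}$ be obtained by averaging $K_{i,T}$ over products of cells. It also satisfies part (1) of the lemma. There are finitely many subtrees up to translation, so by martingale convergence we can choose the partitions such that
$$\|K_{i,T}-k_{i,T}\|_1\le\delta\qquad\text{for all }i,T.$$
We also require that for $f\in\mathcal F$ each of $f$, $f\circ a_i$, and $f\circ b_j$ varies by at most $\varepsilon/4$ on each part of $Z$. Choose a representative point in each part of $Z$. For a cell $q$ of $L_T$ and $x\in T$, let $\psi_x(q)$ represent the part that contains $z_x$.

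\begin{lemma}\label{trees}
Let the subtree $C'$ be obtained from $C$ by adding a leaf $x$. Let $\mathfrak t$ be a finite oriented tree with $r$ edges. Suppose that each edge $g=(g_-,g_+)$ of $\mathfrak t$ is given an index $i_g$ and a subtree $T_g\subset C'$ that meets $C$. For $D\in\{C,C'\}$, assign to a family $(q_v)_{v\in\mathfrak t}$ of cells of $L_D$ the weight
$$\rho_D\big((q_v)\big)=\prod_v\lambda_D(q_v)\prod_gk_{i_g,T_g\cap D}(q_{g_-},q_{g_+}),$$
where the arguments of each kernel are restricted to $T_g\cap D$. Then $\rho_C$ and $\rho_{C'}$ have mass between $1-r\delta$ and $1$. The image of $\rho_{C'}$ under restriction to $C$ is within $3r\delta$ of $\rho_C$ in $\ell^1$.
\end{lemma}
\begin{proof}
Let $\tilde\rho_D$ be the measure on families of labels whose density is the corresponding product of the kernels $K$. Build $\mathfrak t$ from one vertex by adding one leaf at a time. By Lemma~\ref{kernel}(1), every one-vertex marginal is at most $\lambda_D$ at each stage. So each new edge lowers the mass by an amount between $0$ and $\delta$. This proves the mass estimate, for both $\rho_D$ and $\tilde\rho_D$.

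Replacing $K$ by $k$ on one edge $g$ changes the product by at most $\delta$ in $L^1$. To see this, integrate out the other vertices from the leaves toward $g$, using Lemma~\ref{kernel}(1). Thus the image of $\tilde\rho_D$ on cells is within $r\delta$ of $\rho_D$.

Let $e$ be the edge of $C'$ at $x$. To restrict $\tilde\rho_{C'}$ to $C$ we integrate out the variable $w_e$ at every vertex of $\mathfrak t$. These variables occur only in the kernels with $x\in T_g$, and the corresponding edges form a forest. Integrate at one leaf of this forest at a time. Lemma~\ref{kernel}(2) shows that the result is at most $\tilde\rho_C$. By the mass estimate, the two differ by at most $r\delta$.
\end{proof}

\subsection{Constructing the Finite Models}

We use a version with finitely many types of the configuration model of Bollob\'as \cite{bollobas}; compare \cite{bc}.

\begin{defn}
Let $C$ be a subtree, let $o\in C$, and let $N\ge1$. The random graph $\cG(C,o)$ on $\{1,\ldots,N\}$ is constructed as follows.
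\begin{enumerate}
\item Each vertex $v$ independently gets a cell $q_v$ of $L_C$, with law $\lambda_C$.
\item Each vertex has $2d$ {\em slots}, named $(i,+)$ and $(i,-)$. For each slot independently, delete each edge of $C$ independently with probability $\eta$. The remaining component $T$ of $o$ is the {\em mark} of the slot.
\item The slots are given types independently. A slot $(i,+)$ of $v$ with mark $T$ gets the {\em type} $(i,T,q_v|_T,q)$ with probability $k_{i,T}(q_v|_T,q)\lambda_T(q)$. A slot $(i,-)$ gets the type $(i,T,q,q_v|_T)$ with probability $k_{i,T}(q,q_v|_T)\lambda_T(q)$. With the remaining probability a slot is {\em dead}.
\item For each type, choose a uniformly random matching of maximal size between the $+$ slots and the $-$ slots of that type. Put $A_iv=v'$ if the slot $(i,+)$ of $v$ is matched with the slot $(i,-)$ of $v'$.
\end{enumerate}
\end{defn}

Each $A_i$ is a partial injection. For a given type, the numbers of $+$ slots and of $-$ slots are binomial with the same mean. So the expected fraction of vertices at which $A_i$ is undefined is at most $\delta+o(1)$. Here and below $o(1)$ refers to $N\to\infty$ with all other parameters fixed.

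If one slot is added, the uniform matchings before and after can be coupled so that at most one pair is removed and one is added. Indeed, suppose that the slot is added to a side $X$, and call the other side $Y$. If $|X|<|Y|$, match it with a random unused slot. Otherwise, with probability $|Y|/(|X|+1)$, rematch a uniformly random slot of $Y$ with it. Consequently:
\begin{itemize}
\item[$(*)$] If the types of $k$ slots are changed, the matchings can be coupled so that at most $4k$ vertices $v$ see a change in some $A_iv$.
\end{itemize}

Fix $j$, and consider subtrees that contain the identity $1$ and $t_j$. Say that two such graphs {\em agree at $v$} if they have the same $\psi_1(q_v)$, the same $\psi_{t_j}(q_v)$, and the same $A_iv$ for all $i$, where ``undefined'' counts as a value. Let $\bar d$ be the minimum, over all couplings of two random graphs, of the expected fraction of vertices at which they disagree. It satisfies the triangle inequality.

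\begin{lemma}\label{root}
We have $\bar d(\cG(C,1),\cG(C,t_j))\le8d\eta$.
\end{lemma}
\begin{proof}
Use the same cells and the same deleted edges in both constructions. A slot has the same mark in both, and can be given the same type, unless the edge $(1,t_j)$ was deleted for it. The expected number of exceptions is $2d\eta N$. Now apply $(*)$.
\end{proof}

The next proof uses the fact that graphs with small components and similar local statistics are close after renumbering. This is an elementary case of a theorem of Newman and Sohler \cite{ns}.

\begin{lemma}\label{forget}
Let the subtree $C'$ be obtained from $C$ by adding a leaf $x$ at distance $R+1$ from $o$. Then $\bar d(\cG(C,o),\cG(C',o))\le45d\delta+o(1)$.
\end{lemma}
\begin{proof}
Let $\bar x\in C$ be the neighbor of $x$. In either graph call a slot {\em special} if its mark contains $\bar x$. This has probability $(1-\eta)^R$. Special slots are matched only with special slots, and we call the resulting subgraph the {\em special graph}. Its edges are oriented and carry their indices $i$. Decorate each vertex with $q_v|_C$ and with the types of its non-special slots.

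The mark of a non-special slot lies in $C$, and the conditional law of its type given $q_v|_C$ is the same in both constructions. Given the decorated special graph, the remaining edges come from independent uniform matchings.

Explore the special component of a uniformly random vertex. Each type that occurs has a linear number of slots of each sign, and these numbers agree up to $o(N)$ in probability. So, with probability tending to $1$, each live slot met in a bounded number of steps leads to a new vertex. The law of that vertex tends to the law of a vertex conditioned on the type of the slot through which it is entered. The exploration therefore converges to a branching process. Two explorations from independent vertices are asymptotically independent. Hence the fraction of vertices whose decorated component is a given finite rooted tree converges in probability to its probability under this process.

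We compare the two branching processes. Marks are independent of cells, so we may first generate a tree $\mathfrak t$ with marks in $C'$, ignoring the possibility that slots are dead. We use the same tree for both processes, intersecting the marks with $C$ for the first. Since $2d(1-\eta)^R\le1/2$, the expected number of edges of $\mathfrak t$ is at most $1$. In particular both processes are almost surely finite.

In the process for $D\in\{C,C'\}$, a slot $(i,+)$ with mark $T$ at a vertex with cell $q$ leads to a child with cell $q'$ with probability
$$k_{i,T}(q|_T,q'|_T)\,\lambda_T(q'|_T)\cdot\frac{\lambda_D(q')}{\lambda_T(q'|_T)}=k_{i,T}(q|_T,q'|_T)\,\lambda_D(q').$$
The same holds for $(i,-)$ with the arguments of the kernel reversed. So, given the marked tree, the probability that no special slot is dead and the cells are $(q_v)$ is the weight $\rho_D$ of Lemma~\ref{trees}. Average that lemma over $\mathfrak t$. Each process has a dead special slot with probability at most $\delta$, and the laws of the two decorated components are within $3\delta+2\delta=5\delta$ in $\ell^1$.

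Now sample the two decorated special graphs independently, and pair off as many isomorphic components as possible. This gives a renumbering of the second graph after which the decorated special graphs coincide outside a set of expected size at most $(5\delta+o(1))N$. These vertices have $2d$ slots each. By $(*)$ the remaining matchings can be coupled so that the expected fraction of disagreements is at most $(1+8d)5\delta+o(1)$. Finally, apply one independent uniformly random renumbering to both graphs. Both laws are invariant under renumbering, so the result is a coupling of $\cG(C,o)$ and $\cG(C',o)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{models}]
Let $C_x$ be the ball of radius $R$ about $x$ in $\mathcal T$. Let $P$ be the law of the data $(A_1,\ldots,A_d,\psi)$ obtained from $\cG(C_1,1)$ by putting $\psi(v)=\psi_1(q_v)$. This law is supported on a finite set of outcomes.

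Let $f\in\mathcal F$. The expectation of $f(\psi(v))$ is within $\varepsilon/4$ of $\int f\,d\mu$. If $A_iv$ is defined, then the type of that edge has positive $\kappa_{i,T}$-measure. So there are $z$ in the part of $\psi(v)$ and $z'$ in the part of $\psi(A_iv)$ with $z'\in(U_1\times U_2)a_iz$. By \eqref{unif} and the choice of partition,
\begin{equation}\label{horizontal}
|f(\psi(A_iv))-f(a_i\psi(v))|\le3\varepsilon/4.
\end{equation}
In the same way, the definition of a label gives
\begin{equation}\label{vertical}
|f(\psi_{t_j}(q_v))-f(b_j\psi(v))|\le3\varepsilon/4.
\end{equation}

Fix $j$ and let $C=C_1\cup C_{t_j}$. This subtree is obtained from $C_1$ by adding at most $b$ leaves at distance $R+1$ from $1$. It is obtained from $C_{t_j}$ in the same way. Lemmas \ref{root} and \ref{forget} give
$$\bar d\big(\cG(C_1,1),\cG(C_{t_j},t_j)\big)\le2b\cdot45d\delta+8d\eta+o(1)=98d\eta+o(1).$$
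By translation in $\mathcal T$, the graph $\cG(C_{t_j},t_j)$ with the function $v\mapsto\psi_{t_j}(q_v)$ also has law $P$. For large $N$ we thus get a coupling $P_j$ of two outcomes $(A_i,\psi)$ and $(A_i',\psi')$, each of law $P$, with the following property. Outside an expected fraction $102d\eta$ of the vertices, $A_iv$ and $A'_iv$ are defined and equal for all $i$, and by \eqref{vertical}
$$|f(\psi'(v))-f(b_j\psi(v))|\le3\varepsilon/4\qquad(f\in\mathcal F).$$

The tuples $(P,P_1,\ldots,P_d)$ of probability vectors in which both marginals of each $P_j$ equal $P$ form a rational polytope. The expectations above are linear functions on it. So we may assume, at the cost of arbitrarily small errors, that all the probabilities are rational. Then there is a finite set $X$, with an outcome $(A_i^\xi,\psi^\xi)$ attached to each $\xi\in X$, on which the outcomes have distribution $P$. There are also permutations $\tau_j$ of $X$ such that the pair of outcomes at $(\xi,\tau_j\xi)$ has distribution $P_j$. Extend each $A_i^\xi$ to a permutation, and put
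\begin{gather*}
M=X\times\{1,\ldots,N\},\qquad\psi(\xi,v)=\psi^\xi(v),\\
A_i(\xi,v)=(\xi,A_i^\xi v),\qquad B_j(\xi,v)=(\tau_j\xi,v).
\end{gather*}
Property (1) holds by the estimate for the expectation of $f(\psi(v))$. Property (2) follows from \eqref{horizontal}, the property of the $P_j$, and $102d^2\eta<\varepsilon$.
\end{proof}

\subsection{Lattices in Products}

We can now put the three parts together.

\begin{proof}[Proof of Theorem~\ref{main}]
Let $\Gamma$ be a lattice in $G=G_1\times G_2$. Each factor contains a discrete copy of $\F_3$, so $G$ contains a discrete copy of $\Lambda=\F_3\times\F_3$.

We first show that $L^\infty(Z)\rtimes\Lambda$ is embeddable, where $Z=G/\Gamma$. Apply Theorem~\ref{models} to the free generators of the two factors, with $\varepsilon\to0$ and with $\mathcal F$ increasing to a dense subset of $C_0(Z)$. Let $\mathcal M$ be the tracial ultraproduct of the matrix algebras on the resulting finite sets. By (1), the diagonal matrices $f\circ\psi$ define a trace preserving homomorphism on $C_0(Z)$. It extends to a unital embedding $\theta:L^\infty(Z)\to\mathcal M$. By (2), the permutation matrices define a unitary representation $\sigma$ of $\Lambda$ in $\mathcal M$ with $\sigma(g)\theta(f)\sigma(g)^*=\theta(f\circ g^{-1})$. Then
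$$fu_g\mapsto\theta(f)\sigma(g)\otimes u_g$$
embeds $L^\infty(Z)\rtimes\Lambda$ in the embeddable algebra $\mathcal M\vt L(\Lambda)$.

Let $H\le\Lambda$ and $c_n$ be as in Proposition~\ref{rigid}. Let $\Gamma$ act on $G$ on the left and $H$ on the right. A fundamental domain for $\Gamma$ gives a trace preserving isomorphism
$$L^\infty(G)\rtimes(\Gamma\times H)\cong\big(L^\infty(\Gamma\backslash G)\rtimes H\big)\vt B(\ell^2\Gamma).$$
Inversion identifies the $H$-space $\Gamma\backslash G$ with $Z$, so this algebra is embeddable. Its corner at a fundamental domain for $H$ is the untwisted crossed product $L^\infty(G/H)\rtimes\Gamma$, which is therefore embeddable too.

Finally let $\rho$ be a $c_n$-representation of $H$ of finite dimension $m\ge1$. The assignments
$$f\mapsto f\otimes1,\qquad u_\gamma\mapsto\sum_{h\in H}u_\gamma1_{\{y\,:\,\beta(\gamma,y)=h\}}\otimes\rho(h)$$
preserve the relations and the trace of $N_{c_n}$. They embed it in $(L^\infty(G/H)\rtimes\Gamma)\otimes M_m(\C)$, with the normalized trace on $M_m(\C)$. So Theorem~\ref{obstruction} applies.
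\end{proof}

\section{Simple Groups of Higher Rank}

To complete the proof of Theorem~\ref{higher} we must handle groups such as $\SL_3(\R)$, which are not products. We apply Theorem~\ref{obstruction} to a different subgroup.

Let $k$ be a local field. Let $V$ be either $k^2$, or the space of symmetric $2\times2$ matrices with the $\SL_2(k)$-action $X\mapsto gXg^T$. Then $V^*$ is the space of linear forms, respectively quadratic forms, on $k^2$. Choose diagonalizable $s_1,s_2\in\SL_2(k)$ with eigenvalues of absolute value different from $1$ and with four distinct eigenlines. After replacing them by powers, the ping-pong lemma shows that they freely generate a discrete subgroup $F$. In this section $H$ is the unimodular group $V\rtimes F$.

The next proof is an affine form of the usual argument for relative property~(T); see \cite{burger} and \cite[Chapter 1]{bhv}.

\begin{prop}\label{affine}
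The group $H$ has a rigid sequence of cocycles.
\end{prop}
\begin{proof}
The fixed subspaces of $s_1$ and $s_2$ in $V^*$ are zero if $\dim V=2$, and are lines if $\dim V=3$. Choose $w_0\in V^*$ outside their sum. Define an affine action $\alpha_f(w)=fw+b(f)$ of $F$ on $V^*$ by
$$\alpha_{s_1}(w)=s_1(w-w_0)+w_0,\qquad\alpha_{s_2}(w)=s_2w.$$
It extends to the compact space $\mathbb P(V^*\oplus k)$.

This extension has no invariant probability measure. Indeed, each generator acts by a diagonalizable matrix whose distinct eigenvalues have distinct absolute values. So each of its forward orbits converges, and by Poincar\'e recurrence an invariant measure is supported on its fixed points. The two generators have no common fixed point in $V^*$, by the choice of $w_0$. The fixed points of $s_i$ at infinity are the monomials in its two eigenforms, and by unique factorization none of these is common either.

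By weak$^*$ compactness there is now $\kappa>0$ with the following property. For every probability measure $m$ on $V^*$ there are $i$ and a Borel set $Y$ with $|m(\alpha_{s_i}Y)-m(Y)|\ge2\kappa$.

Let $\chi$ be a nontrivial additive character of $k$. For $t\in k\setminus\{0\}$ put
$$c_t\big((v,f),(v',f')\big)=\chi\big(t\langle b(f),fv'\rangle\big).$$
This is a cocycle because $b(ff')=b(f)+fb(f')$, and $c_t\to1$ pointwise as $t\to0$. Let $U$ be a $c_t$-representation. Its restriction to $V$ is a measurable, hence continuous, representation. So $U_v=\int_{V^*}\chi(\langle w,v\rangle)\,dP(w)$ for a spectral measure $P$. The relation $U_fU_vU_f^*=\chi(t\langle b(f),fv\rangle)U_{fv}$ gives
$$U_fP(-tY)U_f^*=P(-t\,\alpha_fY).$$
For a unit vector $\zeta$, the measure $m(Y)=\langle P(-tY)\zeta,\zeta\rangle$ therefore satisfies $|m(\alpha_fY)-m(Y)|\le2\|U_f\zeta-\zeta\|$. Hence $\max_i\|U_{s_i}\zeta-\zeta\|\ge\kappa$, independently of $t$.
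\end{proof}

Embeddability is easier here, because the group is free modulo an amenable subgroup. The argument is in the spirit of \cite{bdj,paunescu}.

\begin{lemma}\label{free}
Let $M$ be an injective von Neumann algebra with separable predual and a trace with $\Tr(1)=\infty$. If $F$ acts on $M$ preserving the trace, then $M\rtimes F$ is embeddable.
\end{lemma}
\begin{proof}
An injective algebra with separable predual and a tracial state is hyperfinite \cite{connes}. So it embeds unitally in $\cR^\omega$, and any two such embeddings are unitarily conjugate.

Choose projections $e_i\in M$ of finite trace whose central supports $z_i$ are orthogonal with sum $1$. Choose partial isometries $v_{ij}$ with $v_{ij}^*v_{ij}\le e_i$ and $\sum_jv_{ij}v_{ij}^*=z_i$. The maps $a\mapsto(v_{ij}^*av_{il})_{j,l}$ embed $z_iM$ in $e_iMe_i\vt B(\ell^2)$. So there is an embedding $\iota:M\to\cR^\omega_\infty$, which we can take to be unital because $\Tr(1)=\infty$.

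If $\iota'$ is another unital embedding, choose a partial isometry $y_i$ from $\iota(e_i)$ to $\iota'(e_i)$ that intertwines the two embeddings of $e_iMe_i$. The unitary $\sum_{i,j}\iota'(v_{ij})y_i\iota(v_{ij})^*$ then conjugates $\iota$ to $\iota'$. In particular each generator of $F$ is implemented on $\iota(M)$ by a unitary. Since $F$ is free, these unitaries define a representation of $F$. Tensoring it with the regular representation embeds $M\rtimes F$ in $\cR^\omega_\infty\vt L(F)$.
\end{proof}

\begin{prop}\label{semidirect}
If a locally compact group $G$ contains $H=V\rtimes F$ as a closed subgroup, then no lattice $\Gamma$ in $G$ has the LLP.
\end{prop}
\begin{proof}
By Theorem~\ref{obstruction} and Proposition~\ref{affine}, it is enough to show that $1_BN_c1_B$ is embeddable for every cocycle $c$ on $H$ and every $B$ of finite measure.

View the $c_{\gamma,\delta}$ as functions on $G=\Omega\times H$, and form the twisted crossed product $M_0$ of $L^\infty(G)$ by $\Gamma$. Since $\Gamma$ has a fundamental domain, $M_0$ is of type I. The group $H$ acts on $M_0$, by right translation on $L^\infty(G)$ and trivially on the $u_\gamma$. Let $M$ be the fixed point algebra of $V$. An invariant mean on the abelian group $V$, regarded as discrete, gives an expectation $M_0\to M$. So $M$ is injective.

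The Fourier coefficients of an element of $M$ lie in $L^\infty(G/V)=L^\infty(\Omega\times F)$. Integrating the coefficient at $e$ against the $\Gamma$-invariant product of $\nu$ and counting measure defines a trace on $M$. The group $F$ normalizes $V$ and preserves this trace. By Lemma~\ref{free}, $M\rtimes F$ is embeddable.

Let $w_f$ be the canonical unitaries in $M\rtimes F$. They commute with $L^\infty(\Omega)$ and with the $u_\gamma$. Let $q$ be the indicator of $\Omega\times\{e\}\subset\Omega\times F$. Let $\Omega_{\gamma,f}$ be the set of $y$ such that $\beta(\gamma,y)$ has image $f$ in $F$. The partial isometry $w_fu_\gamma1_{\Omega_{\gamma,f}}q$ has final projection $1_{\gamma\Omega_{\gamma,f}}q$. Hence
$$v_\gamma=\sum_{f\in F}w_fu_\gamma1_{\Omega_{\gamma,f}}q$$
is a unitary in $q(M\rtimes F)q$. The cocycle identity for $\beta$ gives $v_\gamma v_\delta=v_{\gamma\delta}c_{\gamma,\delta}$. For $a\in L^\infty(\Omega)$ we have $v_\gamma av_\gamma^*=(a\circ\gamma^{-1})q$. If $a$ is integrable, then $\Tr(v_\gamma a)$ is $\int a\,d\nu$ for $\gamma=e$ and is zero otherwise. So $1_Bu_\gamma a1_B\mapsto1_Bv_\gamma a1_B$ extends to an embedding of $1_BN_c1_B$ in $M\rtimes F$.
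\end{proof}

\begin{proof}[Proof of Theorem~\ref{higher}]
We use the following consequence of \cite[Th\'eor\`eme 7.2]{bt}; see also \cite[Section I.1.6]{margulis}. A connected almost $k$-simple group of positive $k$-rank receives a $k$-homomorphism with finite central kernel from $\SL_2$. If its $k$-rank is at least two, it receives one from $\SL_3$ or from $\Sp_4$. Such a homomorphism is a finite morphism, so it is proper on $k$-points.

If two of the $\mathbf G_i$ have positive rank, then two factors of $G$ contain discrete non-abelian free groups, and Theorem~\ref{main} applies.

Otherwise some $\mathbf G_i$ has rank at least two; write $k=k_i$. The group $H=V\rtimes F$ is a closed subgroup of a maximal parabolic subgroup of $\SL_3(k)$ when $V=k^2$. It is a closed subgroup of the Siegel parabolic subgroup of $\Sp_4(k)$ when $V$ consists of symmetric matrices. In both cases it meets the center trivially. So $G$ contains a closed copy of $H$, and Proposition~\ref{semidirect} applies.
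\end{proof}

\section{Examples}

\subsection{Arithmetic Groups With the Haagerup Property}
The group $\SL_2(\Z[1/p])$ is a lattice in $\SL_2(\R)\times\SL_2(\Q_p)$. The group $\SL_2(\Z[\sqrt2])$ is a lattice in $\SL_2(\R)\times\SL_2(\R)$. By Theorem~\ref{main} neither has the LLP. More generally this holds for $\SL_2$ over any ring of $S$-integers of a global field that has infinitely many units. In these groups the centralizer of a non-central element is abelian. So the subgroup $H$ of Subsection~3.2 cannot be found inside the lattice, and the passage to the ambient group is essential to the argument.

\subsection{Groups Acting on a Product of Trees}
Let $T_1$ and $T_2$ be regular trees of finite degree at least three. Each $\Aut(T_i)$ contains a discrete non-abelian free group, so no lattice in $\Aut(T_1)\times\Aut(T_2)$ has the LLP. This includes the finitely presented torsion-free simple groups of Burger and Mozes \cite{bm}. These are amalgams of two finitely generated free groups over subgroups of finite index, so they are assembled from groups with the LP. They have no nontrivial finite quotients. The finite quotients used in our proof are quotients of $H$, and not of the lattice.

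\subsection{Cocompact Lattices in Simple Groups}
Theorem~\ref{higher} applies to all cocompact lattices in $\SL_n(\R)$ and $\SL_n(\Q_p)$ for $n\ge3$, including those that come from division algebras. By Kirchberg's theorem, for each of these groups and each of the groups above,
$$C^*(\Gamma)\otimes_{\max}B(\ell^2)\ne C^*(\Gamma)\otimes_{\min}B(\ell^2).$$
Our arguments do not apply in rank one. They also do not decide whether some infinite group with property (T) has the LLP \cite[Question 1.9]{fw}.

\begin{thebibliography}{99}

\bibitem{bhv} B. Bekka, P. de la Harpe, and A. Valette. {\em Kazhdan's Property (T)}. Cambridge University Press, 2008.

\bibitem{bollobas} B. Bollob\'as. A probabilistic proof of an asymptotic formula for the number of labelled regular graphs. {\em European J. Combin.}, 1:311--316, 1980.

\bibitem{bc} C. Bordenave and P. Caputo. Large deviations of empirical neighborhood distribution in sparse random graphs. {\em Probab. Theory Related Fields}, 163:149--222, 2015.

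\bibitem{bt} A. Borel and J. Tits. Groupes r\'eductifs. {\em Publ. Math. IH\'ES}, 27:55--150, 1965.

\bibitem{bowen} L. Bowen. Free groups in lattices. {\em Geom. Topol.}, 13:3021--3054, 2009.

\bibitem{bdj} N. Brown, K. Dykema, and K. Jung. Free entropy dimension in amalgamated free products. {\em Proc. Lond. Math. Soc.}, 97:339--367, 2008.

\bibitem{burger} M. Burger. Kazhdan constants for $\SL(3,\Z)$. {\em J. Reine Angew. Math.}, 413:36--67, 1991.

\bibitem{bm} M. Burger and S. Mozes. Lattices in product of trees. {\em Publ. Math. IH\'ES}, 92:151--194, 2000.

\bibitem{ce} M.-D. Choi and E. Effros. The completely positive lifting problem for $C^*$-algebras. {\em Ann. of Math.}, 104:585--609, 1976.

\bibitem{connes} A. Connes. Classification of injective factors. {\em Ann. of Math.}, 104:73--115, 1976.

\bibitem{el} G. Elek and G. Lippner. Sofic equivalence relations. {\em J. Funct. Anal.}, 258:1692--1708, 2010.

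\bibitem{fw} F. Fournier-Facio and R. Willett. The Local Lifting Property, Property FD, and stability of approximate representations. arXiv:2603.18456, 2026.

\bibitem{glebe} F. Glebe. A constructive proof that many groups with non-torsion 2-cohomology are not matricially stable. arXiv:2204.10354, 2022.

\bibitem{hall} P. Hall. Finiteness conditions for soluble groups. {\em Proc. London Math. Soc.}, 4:419--436, 1954.

\bibitem{isw} A. Ioana, P. Spaas, and M. Wiersma. Cohomological obstructions to lifting properties for full $C^*$-algebras of property (T) groups. {\em Geom. Funct. Anal.}, 30:1402--1438, 2020.

\bibitem{kirchberg} E. Kirchberg. On non-semisplit extensions, tensor products and exactness of group $C^*$-algebras. {\em Invent. Math.}, 112:449--489, 1993.

\bibitem{margulis} G. A. Margulis. {\em Discrete Subgroups of Semisimple Lie Groups}. Springer, 1991.

\bibitem{ns} I. Newman and C. Sohler. Every property of hyperfinite graphs is testable. {\em SIAM J. Comput.}, 42:1095--1112, 2013.

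\bibitem{nps} R. Nicoara, S. Popa, and R. Sasyk. On II$_1$ factors arising from 2-cocycles of $w$-rigid groups. {\em J. Funct. Anal.}, 242:230--246, 2007.

\bibitem{ozawa} N. Ozawa. About the QWEP conjecture. {\em Internat. J. Math.}, 15:501--530, 2004.

\bibitem{paunescu} L. P\u aunescu. On sofic actions and equivalence relations. {\em J. Funct. Anal.}, 261:2461--2485, 2011.

\bibitem{thom} A. Thom. Examples of hyperlinear groups without factorization property. {\em Groups Geom. Dyn.}, 4:195--208, 2010.

\end{thebibliography}
\end{document}
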